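\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PS}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Pic}{Pic}

\title{Effective abundance from a single differential form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective variety with canonical singularities and pseudoeffective canonical class, and let $L$ be a pseudoeffective integral divisor on $X$. We prove that if $X$ carries one non-zero holomorphic tensor with values in $L$, then $K_X+L$ is abundant and $|m(K_X+L)|$ defines its Iitaka fibration, for an integer $m$ which depends only on $\dim X$. The hypothesis is necessary up to multiples. It can be omitted when $L$ is a nef Cartier divisor and $\chi(X,\OO_X)\neq0$.
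\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We show here that one differential form with values in a pseudoeffective divisor $L$ on a non-uniruled variety $X$ yields sections of $m(K_X+L)$, in a degree $m$ which depends only on the dimension. These sections already define the Iitaka fibration.

The link between twisted forms and pluricanonical sections was established by Lazi\'c and Peternell \cite{LP18}. Assuming the existence of good models in lower dimensions, they proved that a terminal variety with $K_X$ pseudoeffective has $\kappa(X,K_X)\geq0$ if $\Omega_X^{[q]}\otimes\OO_X(mK_X)$ has sections for infinitely many $m$ \cite[Theorem A]{LP18}. They obtained the same conclusion for a nef divisor on a variety with trivial canonical class \cite[Theorem 8.1]{LP18}, and they showed that the forms exist when $\chi(X,\OO_X)\neq0$ and a suitable metric is available.

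\medskip

Much has happened since then. OpenAI proved the abundance conjecture in characteristic zero \cite{OAI26a}, and Hu, Ji and Liu gave a shorter proof \cite{HJL26}. OpenAI also proved the Generalised Abundance Conjecture of \cite{LP20}: if $(X,\Delta)$ is klt, $K_X+\Delta$ is pseudoeffective, and $L$ and $K_X+\Delta+L$ are nef, then $K_X+\Delta+L$ is numerically equivalent to a semiample divisor \cite{OAI26b}. This theorem needs $L$ to be nef, holds only up to numerical equivalence, and gives no bound on the degree of the sections.

Bounds are known in two situations. When $K_X+L$ is big, Birkar and Zhang \cite{BZ16} treated nef $L$, and Birkar \cite{Bir23} treated arbitrary $L$ on Calabi-Yau varieties. When $L=0$, the bound of \cite{BZ16}, which builds on \cite{FM00}, depends on the index and on a Betti number attached to the fibre of the Iitaka fibration. This dependence can be removed by known arguments (compare \cite{CHL24}) once indices of Calabi-Yau pairs are bounded, and they are bounded by \cite{OAI26c}. We claim no novelty for $L=0$.

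For general $L$ there is no bound depending only on the dimension, even on surfaces and even up to numerical equivalence; see Remark \ref{rem:sharp}. We will see that differential forms detect exactly the obstruction, up to a bounded factor.

\subsection*{Effective nonvanishing and abundance}

Let $L$ be an integral Weil divisor on a normal variety $X$. An \emph{$L$-valued tensor} is a non-zero section of $T_X^{\otimes q}\otimes(\Omega_X^1)^{\otimes p}\otimes\OO_X(L)$ over the smooth locus of $X$, for some $p,q\geq0$. A linear system \emph{defines} a fibration if it is non-empty and its rational map is birationally equivalent to that fibration. Our main result is the following.

\begin{thmA}\label{thm:A}
For every $n$ there is a positive integer $m=m(n)$ with the following property. Let $X$ be a projective variety of dimension $n$ with canonical singularities and with $K_X$ pseudoeffective, and let $L$ be a pseudoeffective $\Q$-Cartier integral divisor on $X$. If $X$ carries an $L$-valued tensor, then
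$$\kappa(X,K_X+L)=\nu(X,K_X+L),$$
and $|km(K_X+L)|$ defines the Iitaka fibration of $K_X+L$ for every $k\geq1$.
\end{thmA}

Conversely, a section of $m(K_X+L)$ is an $mL$-valued tensor. Thus the least $b$ for which an $bL$-valued tensor exists governs the least degree in which the Iitaka fibration appears, up to the factor $m(n)$. Compared with \cite{LP18}, one form replaces infinitely many, the twist is any pseudoeffective divisor, and the conclusion is abundance with a uniform bound. For covariant tensors, no positivity of the twist has to be assumed.

\begin{corA}\label{cor:B}
Let $X$ be a projective manifold of dimension $n$ with $K_X$ pseudoeffective, and let $N$ be any integral divisor such that $H^0\big(X,(\Omega^1_X)^{\otimes p}\otimes\OO_X(N)\big)\neq0$. Then $D=N+(p+1)K_X$ satisfies $\kappa(X,D)=\nu(X,D)\geq0$, and $|m(n)D|$ defines its Iitaka fibration.
\end{corA}

For instance, if $K_X\sim0$, then this applies to the canonical class of every foliation, or distribution, on $X$.

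\subsection*{Non-zero Euler characteristic}

The next result is an effective version of \cite[Theorem B and Corollary 8.5]{LP18}, with no assumption on metrics.

\begin{thmA}\label{thm:C}
For every $n$ there is a positive integer $m'=m'(n)$ with the following property. Let $X$ be a projective variety of dimension $n$ with canonical singularities, with $K_X$ pseudoeffective and with $\chi(X,\OO_X)\neq0$. If $L$ is a nef Cartier divisor on $X$, then $\kappa(X,K_X+L)=\nu(X,K_X+L)$, and $|m'(K_X+L)|$ defines the Iitaka fibration of $K_X+L$.
\end{thmA}

In particular, a fixed power of every nef line bundle on a Calabi-Yau manifold of given even dimension defines the associated fibration.

\subsection*{Sketch of the proof}

The proof of Theorem \ref{thm:A} has three parts. The first is qualitative.

\begin{thmA}\label{thm:D}
Let $(X,\Delta)$ be a projective klt pair with $K_X+\Delta$ pseudoeffective, and let $L$ be a pseudoeffective $\Q$-Cartier $\Q$-divisor. Then $K_X+\Delta+L$ is numerically equivalent to an effective $\Q$-divisor.
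\end{thmA}

We prove this by the method of \cite{OAI26a,OAI26b}, in the form given to it in \cite{HJL26}: one compares jets on $X$ with jets on a $\PS^1$-bundle over $X\times X$. Since $L$ is not nef, we must work on infinitely many birational models, on which its Cartier index is not controlled. An adjunction formula with rounding, modelled on \cite[Section 3]{Bir23}, deals with this. We exclude correspondences by constructing $(n-1)$-forms on them.

Theorem \ref{thm:D} gives a fibration $f$ such that $K_X+L$ has numerical dimension zero on the general fibre $F$ and comes from a big divisor on the base. In the second part we show that one section on $F$ gives enough sections on $X$ in bounded degree. The divisor on the base has unbounded denominators, but they are large only where the discriminant of $f$ is close to $1$. In the third part we find the section on $F$. On a minimal model of $F$, the tensor exhibits $L$ as a character of the holonomy group, and we bound the order of all such characters.

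The proofs rest on the preprints \cite{OAI26a,OAI26c,HJL26}; what we use from them is stated in Section \ref{sec:prelim}. We do not use the main theorem of \cite{OAI26b}. The constants are not explicit.

\subsection*{Outline of the paper}

Section \ref{sec:prelim} contains the quoted results and two lemmas on fibrations. In Section \ref{sec:small} we construct subvarieties on which $K+L$ is not big, and in Section \ref{sec:nv} we prove Theorem \ref{thm:D}. Section \ref{sec:eff} bounds the degree of the Iitaka fibration. In Section \ref{sec:tensors} we study tensors on varieties with trivial canonical class, and we finish the proofs.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$ and use the terminology of \cite{KM98}. Divisors have rational coefficients unless we say otherwise. We write $D\preceq D'$ if $D'-D$ is pseudoeffective, and we call $D$ \emph{num-effective} if it is numerically equivalent to an effective divisor. A \emph{fibration} is a surjective morphism with connected fibres between normal projective varieties, and $F$ denotes its very general fibre. We often omit pullbacks from the notation. When we replace a klt pair by a higher smooth model, we choose the klt boundary so that the log canonical divisor increases by an effective exceptional divisor.

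Very general points are taken with respect to the countably many data at hand. A subvariety $V$ through a very general point of $Z$ is a very general member of a covering family, and the given pseudoeffective divisors restrict to pseudoeffective divisors on it. If $Z$ is smooth and $V'\to V$ is generically finite with $V'$ smooth and projective, then $K_Z|_{V'}\preceq K_{V'}$. Canonical classes and intersection numbers on $V$ are computed on a sufficiently high resolution.

\subsection{Good models and indices}

\begin{thm}[\cite{OAI26a}, {\cite[Theorem 1.1]{HJL26}}]\label{thm:good}
Let $(X,\Delta)$ be a log canonical pair, projective over a quasi-projective variety $S$. If $K_X+\Delta$ is pseudoeffective over $S$, then $(X,\Delta)$ has a good model over $S$.
\end{thm}

For $\Q$-factorial dlt pairs we take good models obtained by running an MMP with scaling. If $K_X+\Delta\sim_\Q E\geq0$ has Kodaira dimension zero, such a model contracts exactly the components of $E$.

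\begin{thm}[\cite{OAI26c}]\label{thm:index}
For every $n$ there is an even integer $r(n)>0$ such that $r(n)(K_S+\Delta)\sim0$ for every connected projective slc pair $(S,\Delta)$ of dimension at most $n$ with $K_S+\Delta\sim_\Q0$ and with coefficients in $\{1-\frac1j\mid j\geq1\}\cup\{1\}$.
\end{thm}

The result in \cite{OAI26c} is stated for a finite set of coefficients. Only finitely many of the coefficients above occur, by \cite[Theorem 1.5]{HMX14} applied to the normalisation.

\begin{thm}[{\cite[Theorem 1.1]{Bir23}}]\label{thm:birkar}
Given $d$ and $\varepsilon>0$, there is an integer $m$ such that $|mN|$ is birational whenever $N$ is a nef and big integral divisor on an $\varepsilon$-lc projective variety $X$ of dimension $d$ and $K_X\preceq N$.
\end{thm}

\subsection{Numerical dimension}

We write $\nu$ for Nakayama's numerical dimension and $D=P_\sigma(D)+N_\sigma(D)$ for the Nakayama-Zariski decomposition \cite{Nak04}. The function $\nu$ is monotone for $\preceq$, and it is unchanged by pulling back and adding an effective exceptional divisor. If $\nu(D)=0$, then $D\equiv N_\sigma(D)$, the components of $N_\sigma(D)$ are numerically independent, and $N_\sigma(D)$ is the only effective $\R$-divisor in its numerical class. In particular it is rational.

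\begin{thm}[{\cite[Theorems 1.1 and 1.3]{Leh15}}]\label{thm:lehmann}
Let $L$ be a pseudoeffective $\Q$-Cartier divisor on a normal projective variety $X$.
\begin{enumerate}
\item[(i)] There are a resolution $W\to X$ and a fibration $g\colon W\to Y$ such that $\nu(L|_F)=0$, and such that $g$ contracts every curve $C$ through a very general point with $L\cdot C=0$.
\item[(ii)] If $f\colon X\to Y$ is a fibration with $\nu(L|_F)=0$, then on a higher model of $f$ we have $P_\sigma(L)\equiv P_\sigma(f^*D)$ for an $\R$-divisor $D$ on the base.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:descent}
Let $f\colon X\to Y$ be a fibration and let $L$ be a pseudoeffective $\Q$-Cartier divisor with $\nu(L|_F)=0$. On a higher smooth model of $f$ we have $L\equiv f^*L_Y+N$, where $L_Y$ is a pseudoeffective $\Q$-divisor and $N$ is a $\Q$-divisor with $0\leq N\leq N_\sigma(L)$.
\end{lem}

\begin{proof}
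By Theorem \ref{thm:lehmann}(ii) we may assume that $P_\sigma(L)$ is numerically equivalent to a vertical $\R$-divisor. The horizontal part $N^h$ of $N_\sigma(L)$ then satisfies $N^h|_F\equiv L|_F$, so it is rational. Hence $L-N^h\equiv R$ for a vertical $\Q$-divisor $R$. On an equidimensional model with smooth base, write $R=f^*L_Y+N^v$ with $N^v\geq0$ and with $L_Y$ maximal, and pass to a resolution. Over each prime divisor of the base, $N^v$ misses a component which dominates that divisor. Therefore $N^v\leq N_\sigma(L-N^h)$ by \cite[III.5.1, III.5.2]{Nak04}. Put $N=N^h+N^v$. Then $N\leq N_\sigma(L)$, and so $f^*L_Y$ is pseudoeffective.
\end{proof}

\begin{lem}\label{lem:iitaka}
Let $(X,\Delta)$ be a projective klt pair with $K_X+\Delta$ pseudoeffective, and let $D\succeq K_X+\Delta$ be a num-effective $\Q$-Cartier divisor. There are a resolution $X'\to X$ and a fibration $f\colon X'\to Y$ with $\dim Y=\nu(D)$, such that $f^*A\preceq D$ for a big divisor $A$, and $\nu((D+E)|_F)=0$ for every divisor $E\geq0$ which is exceptional over $X$.
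\end{lem}

\begin{proof}
Let $D\equiv G\geq0$, and choose $\varepsilon>0$ with $(X,\Delta+\varepsilon G)$ klt. Since
$$\varepsilon D\preceq K_X+\Delta+\varepsilon G\preceq(1+\varepsilon)D,$$
we may take the Iitaka fibration of a good model of $(X,\Delta+\varepsilon G)$.
\end{proof}

\subsection{Jets}

Let $Q$ be a big semiample divisor on a projective variety of dimension $d$. We denote by $\epsilon(Q)$ its Seshadri constant at a very general point, and by $\tau(Q)$ the supremum of the multiplicities at that point of members of $|Q|_\Q$. Then $Q^d\leq\tau(Q)^d$, and $Q^s\cdot V\geq\epsilon(Q)^s$ for every $s$-dimensional subvariety $V$ through the point. If $a<\epsilon(Q)$ is a positive integer, then $|kQ|$ generates $ka$-jets there for all sufficiently divisible $k$.

\begin{lem}[\cite{HJL26}]\label{lem:gap}
Let $Q_i$ be big semiample divisors on normal projective varieties of fixed dimension $d\geq2$, with $\epsilon(Q_i)$ bounded and $\tau(Q_i)\to\infty$. After passing to a subsequence, there are subvarieties $V_i$ through very general points, of dimension $0<s<d$, and numbers $a_i\to\infty$, such that:
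\begin{enumerate}
\item[(i)] the degrees $Q_i^s\cdot V_i$ are bounded;
\item[(ii)] $V_i$ is an irreducible component of the intersection of the supports of finitely many members of $|Q_i|_\Q$, each of multiplicity at least $a_i$ along $V_i$.
\end{enumerate}
\end{lem}

These are parts (i) and (ii) of \cite[Proposition 5.5]{HJL26}. They are deduced there from Lemmas 5.3 and 5.4, without the hypothesis on the canonical class, which serves only for part (iii).

On a product, subscripts $1$ and $2$ denote pullbacks from the factors.

\begin{thm}[{\cite[Theorem 4.3]{HJL26}}]\label{thm:jets}
Let $W$ be a projective manifold of dimension $n\geq2$, let $H$ be a $\Q$-divisor and $S$ a Cartier divisor on $W$, and let $q,k,\lambda$ be positive integers with $kH$ Cartier. Let $\xi$ be the tautological class on $\PS(\OO(S_1)\oplus\OO(S_2))\to W\times W$. If $|k(H_1+H_2+q\xi)|$ generates $(n+2)\lambda k$-jets at a general point, then for every $x\in W$ some member of $|2H+qS+\lambda K_W|_\Q$ has multiplicity at least $\lambda$ at $x$.
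\end{thm}

\section{Small subvarieties}\label{sec:small}

We add to Lemma \ref{lem:gap} information on an adjoint divisor of $V_i$. We first need a lower bound for volumes.

\begin{lem}\label{lem:volume}
For every $d$ there is $c(d)>0$ such that the following holds. If $V$ is a projective manifold of dimension $d$, if $K_V$ and an integral divisor $\Lambda$ are pseudoeffective, and if $K_V+\Lambda$ is big, then $\vol(K_V+\Lambda)\geq c(d)$.
\end{lem}

\begin{proof}
On a resolution $V'\to V$ write $K_V+\Lambda\sim_\Q P+N$, with $P$ ample and with $N\geq0$ having simple normal crossings support. The integral divisor $\Lambda'=K_V+\Lambda-\lfloor N\rfloor$ on $V'$ is $\Q$-linearly equivalent to $P+\{N\}$. Thus $K_{V'}+\frac12\Lambda'$ is the big log canonical divisor of a $\frac12$-lc pair. Theorem \ref{thm:birkar} applies to $2K+\Lambda'$ on a minimal model of this pair, and bounds its volume from below. Finally, $\vol(2K_{V'}+\Lambda')\leq3^d\vol(K_V+\Lambda)$.
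\end{proof}

The restriction of a Weil divisor to a subvariety may have large denominators. On a log canonical centre, the discriminant pays for rounding it up.

\begin{lem}\label{lem:rounding}
Let $(Z,\Theta)$ be a projective pair, and let $V$ be a log canonical centre at whose generic point the pair is log canonical. Let $L$ be a $\Q$-Cartier integral divisor whose support does not contain $V$. On any resolution $V'$ of $V$ we have
$$\vol\big(K_{V'}+\lceil L|_{V'}\rceil\big)\leq\vol\big((K_Z+\Theta+L)|_{V'}\big).$$
\end{lem}

\begin{proof}
On the normalisation $V^\nu$ we have $(K_Z+\Theta)|_{V^\nu}\sim_\R K_{V^\nu}+B+M$, where $M$ is the pushforward of a nef divisor and $B\geq0$ is the discriminant \cite{FH23}. By the definition of $B$, if $S$ is a log canonical place over $V$ and $P\subseteq V^\nu$ is a prime divisor, then $\mult_PB\geq1-t$. Here $t$ is the log canonical threshold of the pullback of $P$ to $S$, over the generic point of $P$ and with respect to the different. It suffices to prove that
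\begin{equation}\label{eq:round}
\lceil L|_{V^\nu}\rceil-L|_{V^\nu}\leq B,
\end{equation}
since sections on $V'$ push forward to $V^\nu$, and $M$ becomes effective after adding any ample divisor.

Take a $\Q$-factorial dlt modification $\pi\colon Z'\to Z$ on which such a place $S$ appears, and write $K_{Z'}+\Theta'=\pi^*(K_Z+\Theta)$. All exceptional divisors have coefficient at least $1$ in $\Theta'$. Let $T\subseteq S$ be a prime divisor dominating $P$, and let $e$ be its multiplicity in the pullback of $P$. If $T$ lies on another component of $\Theta'$ of coefficient at least $1$, then $t\leq0$, and \eqref{eq:round} holds at $P$.

Otherwise $\pi^*L$ is integral and $(Z',S)$ is plt at the generic point of $T$. There is then an integer $l$ such that $l$ times every integral divisor is Cartier at that point, and such that $T$ has coefficient at least $1-\frac1l$ in the different \cite[3.35]{Kol13}. Hence $t\leq\frac1{le}$, and $le\cdot\mult_P(L|_{V^\nu})$ is an integer. This gives \eqref{eq:round}.
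\end{proof}

\begin{pro}\label{pro:small}
Let $Z_i$ be normal projective varieties of fixed dimension $d\geq2$ with $|{-}K_{Z_i}|\neq\emptyset$. Let $L_i$ and $M_i$ be $\Q$-Cartier divisors on $Z_i$, with $L_i$ integral and pseudoeffective, and let $Q_i$ be a big semiample divisor on a resolution of $Z_i$. Assume that
$$|M_i-Q_i|_\Q\neq\emptyset,\qquad M_i\preceq4Q_i,\qquad r_iL_i\preceq Q_i\ \text{ with }r_i\to\infty,$$
that $\epsilon(Q_i)$ is bounded, and that $\tau(Q_i)\to\infty$. After passing to a subsequence, there are subvarieties $V_i$ through very general points, of dimension $0<s<d$ and with $Q_i^s\cdot V_i$ bounded, such that $K_{V_i}+L_i|_{V_i}$ is not big whenever $K_{V_i}$ is pseudoeffective.
\end{pro}

\begin{proof}
Take $V_i$ and $a_i$ from Lemma \ref{lem:gap}, and drop the index. Multiples of the divisors in part (ii) span a linear subsystem of some $|kQ|$. At the generic point of $V$, its base ideal is primary for the maximal ideal and has order at least $ka$. So its log canonical threshold $\gamma$ there is at most $d/(ka)$. Take $\gamma$ times the average of many general members, and add $k\gamma$ times a fixed member of $|M-Q|_\Q$ and a fixed anticanonical divisor. The last two do not contain $V$. We obtain $\Theta\geq0$ on $Z$ as in Lemma \ref{lem:rounding}, with $K_Z+\Theta\sim_\Q k\gamma M$. Hence
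$$\vol\big(K_V+\lceil L|_V\rceil\big)\leq\Big(\frac{4d}a+\frac1r\Big)^sQ^s\cdot V,$$
which tends to zero. We conclude by Lemma \ref{lem:volume}.
\end{proof}

\section{Nonvanishing}\label{sec:nv}

In this section we prove Theorem \ref{thm:D}. It is clear on curves, and we assume it in dimensions less than $n$, where $n\geq2$. A \emph{counterexample} is a triple $(X,\Delta,L)$ as in that theorem, with $X$ $\Q$-factorial of dimension $n$, such that $D=K_X+\Delta+L$ is not num-effective. Then $D$ is not big and $\nu(D)>0$. By passing to a $\Q$-factorialisation, it suffices to show that there are no counterexamples.

\begin{lem}\label{lem:fibred}
If $(X,\Delta,L)$ is a counterexample and $E\geq0$ satisfies $\kappa(X,E)\geq1$, then $D+E$ is big.
\end{lem}

\begin{proof}
Suppose not. After resolving a pencil in a multiple of $E$, we have a fibration $f\colon X\to Y$ with $\dim Y\geq1$ such that $D|_F$ is not big. By induction $D|_F$ is num-effective. The relative Hilbert scheme has countably many components, so there is a divisor $G\geq0$ on $X$ with $G|_F\equiv D|_F$. Replace $f$ by the fibration defined by a good model of $(X,\Delta+\varepsilon G)$ over $Y$, for small $\varepsilon>0$. On a higher model we then have $\nu(D|_F)=0$ and $\dim Y<n$.

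By Lemma \ref{lem:descent} we may assume that $L\equiv f^*L_Y+N$, with $L_Y$ pseudoeffective and $N\geq0$. A good model $(X',\Delta')$ of $(X,\Delta)$ over $Y$ has a fibration $f'\colon X'\to Y'$, with $Y'\to Y$ birational, such that
$$K_{X'}+\Delta'\sim_\Q f'^*(K_{Y'}+\Delta_{Y'})$$
for a klt pair $(Y',\Delta_{Y'})$, by \cite[Theorem 0.2]{Amb05}. By induction $K_{Y'}+\Delta_{Y'}+L_Y$ is num-effective. Hence so are $K_X+\Delta+f^*L_Y$ and $D$, a contradiction.
\end{proof}

\begin{lem}\label{lem:contract}
Let $(X,\Delta,L)$ be a counterexample, and let $E\geq0$ be a divisor such that $D+E$ is not big. Then $\nu(K_X+\Delta+E)=0$. For small $\varepsilon>0$, a good model $X'$ of $(X,\Delta+\varepsilon E)$ contracts $E$, and the transform $(X',\Delta',L')$ is a counterexample with $K_{X'}+\Delta'\sim_\Q0$.

Moreover, there is a counterexample $(X,0,L)$ with $K_X\sim0$ and with $L$ integral.
\end{lem}

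\begin{proof}
By Theorem \ref{thm:good} we have $K_X+\Delta\sim_\Q E_0\geq0$. The divisor $D+E_0+E\preceq2(D+E)$ is not big, so $\kappa(X,E_0+E)=0$ by Lemma \ref{lem:fibred}. Theorem \ref{thm:good} for $(X,\Delta+\varepsilon E)$ gives $\nu(E_0+E)=0$, and $X'$ contracts exactly the components of $E_0+E$. If $L'$ were num-effective, then $D+c(E_0+E)\equiv G\geq0$ for some $c>0$. As $D+G$ is not big, what we have just proved gives $\nu(G)=0$, and hence $\nu(D)=0$. This is a contradiction.

Taking $E=0$, we may assume that $K_X+\Delta\sim_\Q0$. If $L+\Delta$ were big, say $L+\Delta\sim_\Q G\geq0$, then $\varepsilon L\sim_\Q K_X+(1-\varepsilon)\Delta+\varepsilon G$ would be effective by Theorem \ref{thm:good}. So we may take $E=\Delta$, and assume that $\Delta=0$. Finally, we pull back to a $\Q$-factorialisation of the index one cover and replace $L$ by a multiple.
\end{proof}

\begin{lem}\label{lem:subvar}
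Let $(X,0,L)$ be a counterexample with $K_X\sim0$. Let $V$ be a projective manifold of positive dimension, and let $V\to X$ be generically finite onto a subvariety through a very general point. Then $K_V$ is pseudoeffective. If $K_V+L|_V$ is num-effective, and in particular if $\dim V<n$, then it is big.
\end{lem}

\begin{proof}
Pull $L$ back to a $\Q$-factorial terminalisation, and so assume that $X$ is terminal. Take $g\colon W\to Y$ as in Theorem \ref{thm:lehmann}(i). Since $\nu(L)>0$, we have $\dim Y\geq1$. We may assume that $V$ maps to $W$. Then $K_W\preceq K_V$, and $K_W$ is effective and contains every exceptional divisor over $X$.

Suppose that $K_V+L\equiv G\geq0$ is not big. The Iitaka fibration of a good model of $(V,\varepsilon G)$ has fibres of positive dimension. A general complete intersection curve in a very general fibre avoids the locus, of codimension at least two, where this model is not isomorphic to $V$. We obtain a curve $C\subseteq V$ through a very general point with $K_V\cdot C=L\cdot C=0$. Thus $g$ contracts $C$, and $C$ has degree zero on every exceptional divisor of $W\to X$. Let $E$ be the pushforward to $X$ of the pullback of a very ample divisor on $Y$. Then $\kappa(X,E)\geq1$ and $(L+E)\cdot C=0$, contrary to Lemma \ref{lem:fibred}.
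\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Suppose that $(X,0,L)$ is a counterexample with $K_X\sim0$ and with $L$ integral.

\medskip

\emph{Step 1.}
Fix an ample divisor $A$ and positive rational numbers $t_i\to0$. By \cite{BCHM}, the $(L+t_iA)$-MMP with scaling of $A$ ends with a model $X_i$ on which $L+t_iA$ is semiample. All its steps are $L$-negative, so $(X_i,0,L)$ is again a counterexample with $K_{X_i}\sim0$. Since $\vol(L+t_iA)\to0$, there are integers $r_i\to\infty$ such that $H_i=r_i(L+t_iA)$ satisfies $1\leq\epsilon(H_i)\leq2$ on $X_i$ for $i\gg0$. From now on we write $X,H,r$ for $X_i,H_i,r_i$, and limits refer to $i\to\infty$. Note that $|H-rL|_\Q\neq\emptyset$.

The numbers $\tau(H)$ are bounded. Otherwise Proposition \ref{pro:small}, with $M=Q=H$, would contradict Lemma \ref{lem:subvar}.

\medskip

\emph{Step 2.}
We define two varieties over $X$ and $X\times X$:
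$$Z'=\operatorname{Proj}_X\bigoplus_{a,b\geq0}\OO_X(aL),\qquad Z=\operatorname{Proj}_{X\times X}\bigoplus_{a,b\geq0}\OO_{X\times X}(aL_1+bL_2),$$
where the grading is by $a+b$. They are normal and equidimensional over their bases, and they are $\PS^1$-bundles over the smooth loci. The variety $Z$ has disjoint $\Q$-Cartier sections $S_0\sim\xi-L_1$ and $S_\infty\sim\xi-L_2$, where $\xi$ is the tautological class, and $K_Z+S_0+S_\infty\sim0$.

For $k$ sufficiently divisible, pick $G\in|kH|$ and $G'\in|k(H+rL)|$. The divisors
$$\Sigma_0=krS_0+G'_1+G_2,\qquad\Sigma_\infty=krS_\infty+G_1+G'_2$$
span a pencil in $|k(H_1+H_2+r\xi)|$. On a resolution of $Z$, let $kT$ be its free part and $\Phi$ its fixed part. Put
$$Q=H_1+H_2+T,\qquad M=2H_1+2H_2+r\xi\sim_\Q Q+\tfrac1k\Phi.$$
As $S_0\cap S_\infty=\emptyset$, we have $\Phi\leq G_1+G_2+G_1'+G_2'\preceq3k(H_1+H_2)$. Therefore
\begin{equation}\label{eq:compare}
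rS_\infty\preceq M\preceq4Q,\qquad rL_1\preceq Q.
\end{equation}
The divisor $T$ has degree $r$ on the general fibre of $Z\to X\times X$, hence $Q^{2n+1}\geq r$ and $\tau(Q)\to\infty$.

Omitting all terms with subscript $2$, we get divisors $Q'$ and $M'$ for $Z'$ with the same properties. A general fibre of either projection $Z\to X$ is isomorphic to $Z'$, and $Q$ restricts to $Q'$ on it.

\medskip

\emph{Step 3.}
We claim that $\epsilon(Q')\to\infty$. If not, Proposition \ref{pro:small} gives subvarieties $V\subseteq Z'$ with $Q'^s\cdot V\leq C$ along a subsequence. If $V$ were a union of fibres of $Z'\to X$, then $Q'^s\cdot V\geq T\cdot H^{s-1}\cdot V\geq r$. So for $i\gg0$ the map $V\to X$ is generically finite onto its image. By Lemma \ref{lem:subvar} it is surjective, say of degree $e$.

Let $D_0$ and $D_\infty$ be the pushforwards to $X$ of $S_0|_V$ and $S_\infty|_V$. They are effective integral divisors with $D_\infty-D_0\sim eL$. By \eqref{eq:compare},
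$$(L+D_\infty)\cdot H^{n-1}\leq5C/r\longrightarrow0.$$
If $L+D_\infty$ were big, then the left-hand side would be at least $\vol(L+D_\infty)^{1/n}$, by the Khovanskii-Teissier inequality and since $H^n\geq1$. This volume is at least $c(n)$, by Lemma \ref{lem:volume} applied to the round-up of the pullback to a resolution. Hence $L+D_\infty$ is not big for $i\gg0$, and $\nu(D_\infty)=0$ by Lemma \ref{lem:contract}. As $eL\preceq D_\infty$, we get $\nu(L)=0$, a contradiction.

\medskip

\emph{Step 4.}
We claim that $\epsilon(Q)\to\infty$. If not, Proposition \ref{pro:small}, applied with the divisor $L_1$, gives subvarieties $V\subseteq Z$ with $Q^s\cdot V\leq C$. Let $V_y$ be a component of a very general fibre of the second projection from $V$ to its image in $X$, and let $e=\dim V_y$. Then
$$C\geq Q^e\cdot H_2^{s-e}\cdot V\geq Q'^e\cdot V_y\geq\epsilon(Q')^e.$$
By Step 3 we have $e=0$ for $i\gg0$, and the same holds for the first projection. Thus $K_V$ is pseudoeffective and $K_V+L_1$ is not big. By Lemma \ref{lem:subvar}, $\dim V=n$ and $(V,0,L_1)$ is a counterexample, where $V$ now denotes a resolution. By Lemma \ref{lem:contract} we have $\kappa(V)=0$.

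Let $W$ be a resolution of $X$, and let $\omega\neq0$ be a holomorphic $n$-form on $W$. The manifold $V$ is a very general fibre of a smooth projective family $\mathcal V\to S$ with a dominant morphism to $W\times W$. Both pullbacks $\omega_1,\omega_2$ of $\omega$ are non-zero on $V$, and $h^0(V,K_V)=1$. After shrinking $S$, there is therefore a function $c$ on $S$ such that $\theta=\omega_2-c\,\omega_1$ vanishes on every fibre. Given a tangent vector to $S$ at $[V]$, the contractions of $\theta$ with its local lifts restrict to a well-defined holomorphic $(n-1)$-form on $V$.

At a general point $x\in V$ the map $\mathcal V\to W\times W$ is a submersion. So every vector of the form $(0,w)$ lifts to a tangent vector of $\mathcal V$ at $x$. The value at $x$ of the corresponding form is the pullback of $\iota_w\omega$ under the second projection. These values span $\Omega^{n-1}_{V,x}$, hence $h^0(V,\Omega_V^{n-1})\geq n$.

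A good model $V_0$ of $V$ has rational singularities and $K_{V_0}\sim0$. Serre duality on $V_0$ gives
$$h^1(V,\OO_V)=h^{n-1}(V,\OO_V)\geq n.$$
By \cite{Kaw81}, $V$ is birational to an abelian variety, and $V_0$ is that abelian variety. Pseudoeffective divisors on abelian varieties are num-effective, which contradicts Lemma \ref{lem:contract}.

\medskip

\emph{Step 5.}
Fix a positive integer $\lambda$. For $i\gg0$ and $k$ sufficiently divisible, the system $|kQ|$, and hence $|kM|$, generates $(n+2)\lambda k$-jets at a general point. Let $p\colon W\to X$ be a resolution and put $S=\lceil p^*L\rceil$. Then $H^0(W,2kH+jS)=H^0(X,2kH+jL)$ for $j\geq0$, so Theorem \ref{thm:jets} applies to $2H$, $S$ and $q=r$. It gives a member of $|4H+rS+\lambda K_W|_\Q$ of multiplicity at least $\lambda$ at a very general point. Push it forward to $X$ and add a member of $|H-rL|_\Q$. We obtain $5\tau(H)\geq\lambda$. As $\lambda$ is arbitrary, this contradicts Step 1.
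\end{proof}

\section{Effective Iitaka fibrations}\label{sec:eff}

Let $f\colon X\to Y$ be a fibration with $X$ klt of dimension $n$ and with $K_X\sim_\Q0$ over $Y$. The canonical bundle formula \cite{Amb04} gives $K_X\sim_\Q f^*(K_Y+B+M)$, where $(Y,B+M)$ is a generalised klt pair. The coefficient of a prime divisor $P$ in $B$ is $1-t$, where $t$ is the log canonical threshold of $f^*P$ over the generic point of $P$. These coefficients lie in a DCC set depending only on $n$, by \cite[Theorem 1.1]{HMX14}. The following consequence of Theorem \ref{thm:index} is the usual link between indices and denominators; we include a proof.

\begin{lem}\label{lem:denominators}
Assume that $F$ has canonical singularities, and let $r=r(n)$. Then $rK_X$ is trivial on the generic fibre, and we may choose $M$ so that $rM$ is a nef Cartier divisor on a resolution of $Y$.
\end{lem}

\begin{proof}
The first claim is Theorem \ref{thm:index}. Define $M$ by means of a relative $r$-canonical form $\omega$ which generates on the generic fibre. Since $M$ is the pushforward of a nef divisor on a sufficiently high resolution, it suffices to show that the coefficient $\mu$ of $rM$ along any prime divisor $P$ over $Y$ is an integer. Cutting by general hyperplanes, we may assume that the base is a curve, with local parameter $t$ at $P$. Put $\Omega=\omega\otimes(dt/t)^{\otimes r}$. By the definition of $B$ and $M$,
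$$\mu=\min_E\frac{\ord_E\Omega+r}{\ord_Et},$$
where $E$ runs over the divisors over $X$ which map to $P$.

Take a log resolution with the reduced fibre as boundary, and let $f'\colon(X',S)\to Y$ be a good model of it near $P$. This pair is $\Q$-factorial and dlt, $S$ is the reduced fibre, and $K_{X'}+S\sim_\Q0$ over $Y$. Hence
$$G:=\operatorname{div}\Omega+rS=\mu f'^*P.$$
Let $e$ be the denominator of $\mu$. Since $G$ is integral, $e$ divides all multiplicities of $f'^*P$, so the normalised base change $\pi\colon\widetilde X\to X'$ given by $u^e=t$ is \'etale in codimension one. Thus $\widetilde X$ is klt, and its reduced fibre $\widetilde S=\pi^*S$ is connected and Cohen-Macaulay \cite[Corollary 5.25]{KM98}.

The pair $(S,\Diff)$ is slc, and $r(K_S+\Diff)\sim0$ by Theorem \ref{thm:index}. In particular $r\Diff$ is integral. So away from a subset of codimension two in $S$, the divisor $G$ is Cartier along $S$ and $\OO(G)|_S$ has a generator. Its pullback differs from the generator $u^{-\mu e}$ of $\OO(\pi^*G)$ by a unit. This unit extends to $\widetilde S$, hence is constant. But the Galois group acts on it by a character of order $e$. Therefore $e=1$.
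\end{proof}

The next result is a variant of \cite[Theorem 1.3]{Bir23} for generalised pairs and for divisors with denominators.

\begin{pro}\label{pro:base}
Let $d,r$ be positive integers and let $I\subseteq[0,1)\cap\Q$ be a DCC set. There is a constant $C$ with the following property. Let $(Y,B+M)$ be a projective generalised klt pair of dimension $d$, such that the coefficients of $B$ lie in $I$ and $rM$ is nef and Cartier on a resolution. Let $A$ be a nef and big $\Q$-Cartier divisor. Assume that
\begin{enumerate}
\item[(i)] $0\preceq K_Y+B+M\preceq A$;
\item[(ii)] for every prime divisor $P$, the denominator of $\mult_PA$ is at most $1/(1-\mult_PB)$.
\end{enumerate}
Then some resolution of $Y$ carries a basepoint free divisor $H\preceq CA$ which defines a birational morphism.
\end{pro}

\begin{proof}
We may assume that $I$ contains $1-\frac1j$ for all $j\geq1$. By \cite[Theorem 1.6]{BZ16}, only a finite subset $I_0\subseteq I$ occurs among the coefficients of generalised log canonical pairs of dimension at most $d$, with data as above, whose log canonical divisor is numerically trivial. We include $0$ in $I_0$.

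Let $Y_1\to Y$ be a log resolution of $B$ and $A$ on which $rM$ is nef and Cartier. Let $B_1$ be the proper transform of $B$ plus $1-\frac1j$ times the reduced exceptional divisor. We take $j$ so large that $1-\frac1j\notin I_0$ and that $K_{Y_1}+B_1+M$ exceeds the pullback of $K_Y+B+M$ by an exceptional divisor $E\geq0$. Let $R$ be the reduced sum of the components of $B_1$ whose coefficients are not in $I_0$.

\medskip

\emph{Step 1.}
We claim that there is a rational number $\delta>0$, depending only on $d,r,I$, such that $B_1-\delta R\geq0$ and $K_{Y_1}+B_1-\delta R+M$ is pseudoeffective.

Otherwise there is a sequence of counterexamples with $\delta\to0$. For each of them, an MMP ends with a Mori fibre space \cite[Lemma 4.4]{BZ16}. On its general fibre, $R\neq0$ and
$$K+B_1-\delta'R+M\equiv0\quad\text{for some }0\leq\delta'<\delta.$$
By the ACC for generalised log canonical thresholds \cite[Theorem 1.5]{BZ16}, the pair with boundary $B_1$ is generalised log canonical on this model for all but finitely many terms. Pass to a subsequence along which $\delta'$ is non-increasing. The coefficients of the divisors $B_1-\delta'R$ then form a DCC set, so on the fibres they form a finite set by \cite[Theorem 1.6]{BZ16}. Since $I$ is a DCC set, this forces $\delta'=0$ eventually. But then the horizontal components of $R$ have their coefficients in $I_0$, a contradiction.

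\medskip

\emph{Step 2.}
In this step, bounded means bounded in terms of $d,r,I$. By (ii) there is a bounded positive integer $l$ such that $\Gamma=\lceil lA\rceil-lA$ is supported on $R$. Choose a divisor $B^*$ with bounded denominators such that $B_1-\delta R\leq B^*\leq B_1-\frac\delta2R$, and put
$$\Psi=K_{Y_1}+B^*+M+\tfrac\delta4\lceil lA\rceil.$$
By Step 1 this divisor is big, and a bounded multiple of it is integral. It is the log canonical divisor of the generalised pair with boundary $B^*+\frac\delta4\Gamma\leq B_1-\frac\delta4R$ and with nef part $M+\frac{\delta l}4A$. This pair is $\varepsilon$-lc for $\varepsilon=\min\{\frac\delta4,1-\max I_0\}$. It has a minimal model by \cite[Lemma 4.4]{BZ16}, and Theorem \ref{thm:birkar} applies on that model. Hence $|w\Psi|$ is birational for a bounded $w$.

Let $H$ be the free part of $|w\Psi|$ on a higher model, and put $C=w(1+\frac{\delta l}4)$. By (i) we have $H\preceq CA+wE$. As $H$ is nef and $E$ is exceptional over $Y$,
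$$wE\leq N_\sigma(CA+wE)\leq N_\sigma(CA+wE-H).$$
Therefore $H\preceq CA$.
\end{proof}

\begin{thm}\label{thm:effective}
For every $n$ there is an integer $k_0(n)$ with the following property. Let $X$ be a projective manifold of dimension $n$ with $K_X$ pseudoeffective, and let $D\succeq K_X$ be an integral divisor. Let $f\colon X\to Y$ be a fibration such that $\nu(D|_F)=0$ and $f^*A\preceq D$ for a big divisor $A$. If $H^0(F,\OO_F(D))\neq0$, then $|kD|$ defines $f$ for all $k\geq k_0(n)$.
\end{thm}

\begin{proof}
We may assume that $d=\dim Y\geq1$. We pass freely to higher smooth models $X'$, replacing $D$ by $D+K_{X'/X}$.

\medskip

\emph{Step 1.}
By Lemma \ref{lem:descent} applied to $D-f^*A$, we may assume that $D\equiv f^*A+N$, where $A$ is ample and $N\geq0$ has simple normal crossings support. The divisor of a section of $\OO_F(D)$ equals $N|_F$, since $\nu(D|_F)=0$. Hence $N|_F$ is integral and $(D-N)|_F\sim0$. The kernel of $\Pic^0(X)\to\Pic^0(F)$ is $f^*\Pic^0(Y)$ up to torsion, so after changing $A$ we have $D\sim_\Q f^*A+N$. The integral divisor $D_1=D-\lfloor N\rfloor$ is trivial on the generic fibre, and
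$$D_1\sim_\Q f^*A+\{N\}\sim_\Q\Delta$$
for a vertical divisor $\Delta$ with $(X,\Delta)$ klt.

The Iitaka fibration of $K_X+\Delta$ is birational to $f$. Let $X'\to Y'$ be this fibration on a good model of $(X,\Delta)$. Next take a good model $X''$ of $(X',0)$ over $Y'$, with its fibration $g\colon X''\to Y''$. The morphism $Y''\to Y'$ is birational. The general fibre of $g$ is klt, has numerically trivial canonical class and is not uniruled, so it is canonical. We have
$$K_{X''}\sim_\Q g^*(K_{Y''}+B+M)$$
with $M$ as in Lemma \ref{lem:denominators}, and $K_{X''}+\Delta$ is the pullback of a nef and big divisor on $Y''$.

The integral divisor $r(n)(K_{X''}+D_1)$ is trivial on the generic fibre of $g$, so it is linearly equivalent to a vertical integral divisor. That divisor is $\Q$-linearly equivalent to a pullback, hence it is equal to $g^*A''$ for a nef and big $\Q$-Cartier divisor $A''$. If a component of $g^*P$ dominates the prime divisor $P$ and has multiplicity $e$, then $e\mult_PA''$ is an integer and $\mult_PB\geq1-\frac1e$. Thus both hypotheses of Proposition \ref{pro:base} hold for $A''$. On a common resolution,
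$$g^*A''\preceq r(n)(K_X+\Delta)\preceq2r(n)D.$$
Therefore we may assume that $Y$ carries a basepoint free divisor $H$, defining a birational morphism, such that $f^*H\preceq CD$ for a constant $C$ depending only on $n$.

\medskip

\emph{Step 2.}
Let $k\geq(n+1)C+2$. The divisor $kD-K_X-(d+1)f^*H$ dominates $D$ for $\preceq$, and it has numerical dimension zero on $F$. By Lemma \ref{lem:descent} we may assume that
$$kD-K_X-(d+1)f^*H\equiv f^*A_1+N_1,$$
with $A_1$ ample and with $N_1\geq0$ having simple normal crossings support. Put
$$\mathcal F=f_*\OO_X\big(kD-(d+1)f^*H-\lfloor N_1\rfloor\big).$$
A non-zero section of $\OO_F(kD)$ has divisor $N_1|_F+N_\sigma(K_F)$, again because $\nu(D|_F)=0$. Hence $\mathcal F\neq0$.

The divisor defining $\mathcal F$ is numerically equivalent to $K_X+\{N_1\}+f^*A_1$. By Koll\'ar's vanishing theorem \cite[Chapter 10]{Kol95}, the sheaves $\mathcal F(jH)$ have no higher cohomology for $j\geq0$. So $h^0(Y,\mathcal F(jH))$ is a non-zero polynomial in $j\geq0$ of degree at most $d$. It is non-zero for some $j\leq d$, and hence for $j=d$. This shows that $|kD-f^*H|\neq\emptyset$. Since $\kappa(F,D|_F)=0$, the system $|kD|$ defines $f$.
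\end{proof}

\section{Tensors on Calabi-Yau varieties}\label{sec:tensors}

It remains to find a section on the fibre. We use the following results on a projective variety $X$ with canonical singularities and $K_X\equiv0$, see \cite[Theorems A, B and 8.1]{GGK19} and \cite[Theorem 1.5]{HP19}.

Fix a polarisation and the associated singular Ricci-flat metric. Let $G\subseteq U(V)$ be its holonomy group, where $V$ is the tangent space at a smooth point. The reflexive tensor sheaves of $X$ are polystable of slope zero, their saturated subsheaves of slope zero are parallel, and holomorphic tensors are parallel. There is a quasi-\'etale cover $A\times\prod_jY_j\to X$, where $A$ is abelian and each $Y_j$ is an irreducible Calabi-Yau or symplectic variety, whose holonomy group is the identity component $G^\circ$. Accordingly $V=V_0\oplus\bigoplus_jV_j$ and $G^\circ=\prod_jG_j$. Here $G_j$ is the stabiliser in $U(V_j)$ of the volume form, respectively of the symplectic form, $\omega_j$ of $Y_j$.

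\begin{lem}\label{lem:holonomy}
If $\dim X\leq n$, then the exponent of $G/G^\circ$ is bounded in terms of $n$.
\end{lem}

\begin{proof}
Let $\widehat X\to X$ be the Galois closure of the cover above. An element $g\in G$ acts on the parallel tensors of $\widehat X$ as a deck transformation $\gamma$ does. Since $g$ normalises $G^\circ$, it preserves $V_0$ and permutes the other $V_j$. Replacing $g$ by $g^{n!}$, we may assume that it preserves each $V_j$. It then multiplies $\omega_j$ by a constant.

Let $\widehat X\to\widehat Y_j\to Y_j$ be the Stein factorisation. The first map is equidimensional and $\gamma$ preserves the foliation by its fibres, so $\gamma$ acts on $\widehat Y_j$. The second map is quasi-\'etale, so $\widehat Y_j$ is canonical with trivial canonical class. The quotient $\widehat Y_j/\langle\gamma\rangle$, with its branch divisor, is a klt pair as in Theorem \ref{thm:index}. Hence $\gamma^{r(n)}$ fixes the volume form of $\widehat Y_j$, and a bounded power of $\gamma$ fixes $\omega_j$.

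The space $V_0^*$ is the space of holomorphic $1$-forms on $\widehat X$. The action of $\gamma$ on it has bounded order, since $\gamma$ has finite order and acts on a lattice of rank at most $2n$. Thus a bounded power of $g$ is the identity on $V_0$ and fixes every $\omega_j$. That power lies in $G^\circ$.
\end{proof}

\begin{pro}\label{pro:fibre}
For every $n$ there is a positive integer $m_1(n)$ with the following property. Let $F$ be a projective manifold of dimension at most $n$, and let $L$ be an integral divisor. Assume that $K_F$ and $L$ are pseudoeffective, that $\nu(K_F+L)=0$, and that $F$ carries an $L$-valued tensor. Then $|m_1K_F|$ and $|m_1L|$ are non-empty.
\end{pro}

\begin{proof}
Let $F'$ be a good model of $(F,\varepsilon N_\sigma(L))$ for small $\varepsilon>0$. It contracts the components of $N_\sigma(K_F)$ and of $N_\sigma(L)$, so $K_{F'}\equiv0$ and the transform $L'$ of $L$ is numerically trivial. As $F'$ is klt and not uniruled, it is canonical.

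The tensor embeds $\OO_{F'}(-L')$ in a reflexive tensor sheaf. Both have slope zero, so this subsheaf is saturated and parallel. It is therefore given by a character of the holonomy group $G$. The group $G^\circ$ is semisimple, so the character factors through $G/G^\circ$. By Lemma \ref{lem:holonomy} and Theorem \ref{thm:index}, there is $m_1=m_1(n)$ with $m_1L'\sim0$ and $m_1K_{F'}\sim0$.

Thus $m_1L$ is linearly equivalent to an integral divisor supported on the contracted divisors. These are numerically independent, so that divisor is $m_1N_\sigma(L)$, which is effective. The same argument applies to $K_F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:D}, Lemma \ref{lem:iitaka} applies to $K_X+L$. Let $\pi\colon X'\to X$ and $f\colon X'\to Y$ be as in that lemma. Let $L'=\lceil\pi^*L\rceil+E$, where the integral exceptional divisor $E\geq0$ is so large that the given tensor extends to an $L'$-valued tensor on $X'$. The divisor $D=K_{X'}+L'$ exceeds $\pi^*(K_X+L)$ by an effective exceptional divisor. So the multiples of $D$ and of $K_X+L$ have the same sections, and $\nu(D|_F)=0$.

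The normal bundle of $F$ is trivial. Hence the restriction to $F$ of a tensor bundle of $X'$ has a filtration whose graded pieces are sums of tensor bundles of $F$. It follows that $F$ carries an $L'|_F$-valued tensor. By Proposition \ref{pro:fibre} we have $H^0(F,\OO_F(m_1D))\neq0$. Theorem \ref{thm:effective}, applied to $m_1D$, shows that $|km_1D|$ defines $f$ for $k\geq k_0$. In particular $\kappa(D)=\dim Y=\nu(D)$, and we take $m=k_0m_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Let $\alpha$ be a movable curve class. Torsion-free quotients of $\Omega_X^1$ have pseudoeffective determinant \cite{CP11,CP19}, so $\mu^{\max}_\alpha(\Omega^1_X)\leq K_X\cdot\alpha$. By \cite[Theorem 4.2]{GKP16} we get $-N\cdot\alpha\leq pK_X\cdot\alpha$. Thus $L=N+pK_X$ is pseudoeffective by \cite{BDPP}. Since $\OO_X(-K_X)$ is a direct summand of $T_X^{\otimes n}$, the given section is an $L$-valued tensor, and Theorem \ref{thm:A} applies.
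\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Passing to a resolution does not change $\chi(X,\OO_X)$. By Theorem \ref{thm:D} and Lemma \ref{lem:iitaka}, we may therefore assume that $X$ is smooth and carries the fibration $f\colon X\to Y$ associated with $D=K_X+L$. As $N_\sigma(L)=0$, Lemma \ref{lem:descent} allows us to assume that $L\equiv f^*L_Y$.

The polynomial $\chi(X,K_X+bL)$ in $b$ has degree at most $n$ and does not vanish at $b=0$. So it is non-zero for some integer $1\leq b\leq n+1$, and $R^if_*\OO_X(K_X+bL)\neq0$ for some $i$. This sheaf is torsion-free by \cite[Chapter 10]{Kol95}, hence $H^i(F,K_F+bL|_F)\neq0$. The line bundle $\OO_F(bL)$ is unitary flat, and the hard Lefschetz theorem gives
$$H^0\big(F,\Omega_F^{\dim F-i}\otimes\OO_F(bL)\big)\neq0.$$
By Proposition \ref{pro:fibre}, the divisor $(n+1)!\,m_1D$ has a section on $F$. We conclude by Theorem \ref{thm:effective}.
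\end{proof}

\begin{rem}\label{rem:sharp}
The hypotheses of Theorems \ref{thm:A} and \ref{thm:C} cannot simply be removed.

(a) Let $X$ be the elliptic modular surface over $X_1(k)$ for large $k$, with fibre $F$, zero section $\sigma_0$ and a section $\sigma$ of order $k$. Then $K_X$ is nef and $\chi(X,\OO_X)>0$. For $a\gg0$ a multiple of $L=\sigma-\sigma_0+aF$ is effective. Numerically trivial line bundles on $X$ are trivial on the generic fibre. Hence no line bundle numerically equivalent to $m(K_X+L)$ has a section unless $k$ divides $m$. So the tensor is needed in Theorem \ref{thm:A}, even up to numerical equivalence, and nefness is needed in Theorem \ref{thm:C}.

(b) A non-torsion line bundle of degree zero on an elliptic curve shows that $\chi(X,\OO_X)\neq0$ is needed in Theorem \ref{thm:C}.

(c) Let $X$ be the blow-up of $\PS^2$ in nine very general points, and let $L=-2K_X$. Then $L$ is nef and effective, but $\kappa(X,K_X+L)=0$ and $\nu(X,K_X+L)=1$. So $K_X$ must be pseudoeffective in both theorems.
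\end{rem}

\begin{rem}
When $K_X\equiv0$, one may hope that a bounded multiple of every pseudoeffective integral divisor is numerically equivalent to an effective integral divisor, with no tensor given. We have not proved this. By Theorem \ref{thm:effective}, what is missing is a bound for the order of $L$ on a minimal model of the fibre $F$, after a numerically trivial twist on $X$.
\end{rem}

\end{document}
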